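\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{THEOREM}[section]
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathrm P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OL}{\mathcal O_L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathsf L}

\begin{document}
\title{Limit Laws for the Quadratic Wasserstein Distance\\
under the Null Hypothesis in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fluctuations of the squared quadratic Wasserstein distance between
an empirical measure and the distribution from which the sample is drawn. The
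density is Lipschitz and bounded away from zero on a bounded convex domain
$\Omega\subset\R^d$. The usual central limit theorem degenerates in this
situation, and we find its replacement for every $d\ge2$. For $d=2,3$ the
fluctuations have order $1/n$ and the limit is a weighted sum of centered
chi-square variables. For $d=4$ the limit is normal and the variance is
asymptotic to $|\Omega|\log n/(4\pi n)^2$. For $d\ge5$ the limit is normal and
the variance has exact order $n^{-1-4/d}$.

The proofs start from a Bahadur representation for the potential of the
empirical multivariate quantile function. As an application we obtain the local
power of the Wasserstein goodness-of-fit test in dimensions two and three.
\end{abstract}

\section{Introduction}

The Wasserstein distance is a standard measure of discrepancy between a sample
and a model. On the real line its square is the integrated squared difference
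of two quantile functions. This remains true in $\R^d$ if quantile functions are
defined as optimal transport maps, as in Chernozhukov et al.\ (2017). To use the
distance for inference one needs its distribution when the model is correct.
The same question arises in probability as the fluctuation problem for random
optimal matching.

Let $\mu_n$ be the empirical measure of $n$ observations from $\mu$. For $d=1$
the limit law of $W_2^2(\mu_n,\mu)$ follows from the theory of the quantile
process; see del Barrio et al.\ (2005). Finitely supported $\mu$ were treated by
Sommerfeld and Munk (2018). In general dimension, del Barrio and Loubes (2019)
proved a central limit theorem at rate $\sqrt n$ for the centered distance from
$\mu_n$ to a fixed measure. Their limiting variance vanishes when that measure
is $\mu$ itself. The tests of Hallin et al.\ (2021) therefore rely on
simulation. The survey of del Barrio et al.\ (2025) describes the distributional
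theory.

The mean of $W_2^2(\mu_n,\mu)$ has been studied since Ajtai et al.\ (1984).
Caracciolo et al.\ (2014) proposed to linearize the Monge--Amp\`ere equation, and
Ambrosio, Stra and Trevisan (2019) used this to find the leading term of the
mean in the plane. Linearizations of the transport map are due to Ambrosio,
Glaudo and Trevisan (2019), Goldman et al.\ (2021) and Goldman and Huesmann
(2022), and to Manole et al.\ (2023) for smoothed estimators. Closest to our
question, Ledoux (2019) obtained a chi-square type limit for the linearized cost
and raised the problem for $W_2^2$ itself. The obstacle is that the error of
linearizing the cost is too large to be discarded, so its \emph{fluctuations}
have to be controlled. Poincar\'e's inequality gives
$\Var W_2^2\le Cn^{-1}\E W_2^2$, which we shall see is of the wrong order for
every $d\ge2$.

We know of no earlier derivation of the null limit law of $W_2^2$ for a
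continuous distribution with $d\ge2$. This account is limited to the work known
to us, and very recent preprints may overlap with special cases.

Our approach resembles that of Chao et al.\ (2014). To construct confidence
corridors for a non-smooth multivariate quantile estimator, they replace the
estimator over its whole domain by the linear term of a Bahadur representation
and approximate only that term by a Gaussian object. We likewise linearize the
transport-based quantile function, and add three things. First, we prove a
Bahadur representation for its potential in every $L^q$. The remainder is
controlled by an elementary inequality which needs no regularity theory for the
Monge--Amp\`ere equation. Second, we transfer the representation to the cost by
the Efron--Stein inequality, a device used by del Barrio and Loubes (2019) at
first order. This settles $d\le4$. Third, for $d\ge5$ the linear term no longer
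dominates, but the representation shows that every observation acts on the
potential almost locally. We deduce normality from a bound on second
differences, in the spirit of Chatterjee (2008).

Section~\ref{sec:main} introduces the notation and states the limit theorems.
Section~\ref{sec:app} applies them to testing. The assumptions and the results
we quote are collected after the references in Appendix~\ref{sec:ass}. Complete
proofs are in Appendix~\ref{sec:proofs}.

\section{Asymptotic distribution of the transport cost}\label{sec:main}

\subsection{Prerequisites}

Let $X_1,\dots,X_n$ be independent with law $\mu$, which has density $\rho$ on
$\Omega\subset\R^d$, and let $\mu_n=n^{-1}\sum_i\delta_{X_i}$. We write $W_p$ for
the Wasserstein distance of order $p$, $\|\cdot\|_q$ for the norm of $L^q(\mu)$,
and
\[
c(x,y)=\tfrac12|x-y|^2,\qquad S(\nu)=\tfrac12W_2^2(\nu,\mu).
\]
For a finitely supported probability measure $\nu$ on $\Omega$, the optimal map
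from $\mu$ to $\nu$ is $T(x)=x+\nabla a(x)$, where $a+|\cdot|^2/2$ is convex. We
normalize by $\int a\,d\mu=0$ and put
$b(y)=\inf_{x\in\Omega}\{a(x)+c(x,y)\}$. Then
\begin{equation}\label{dual}
b(y)\le a(x)+c(x,y),\ \text{ with equality if }y=T(x),\qquad
S(\nu)=\int b\,d\nu .
\end{equation}
Any pair $(a,b)$ satisfying this inequality on $\Omega\times\operatorname{supp}\nu'$
gives the lower bound $S(\nu')\ge\int b\,d\nu'-\int a\,d\mu$. For $\nu=\mu_n$ we
write $T_n,a_n,b_n$. The map $T_n$ is the empirical quantile function with
reference measure $\mu$, and its population counterpart is the identity.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of
$\mathcal A=-\rho^{-1}\operatorname{div}(\rho\nabla\,\cdot\,)$ with Neumann
boundary conditions, and let $e_k$ be orthonormal eigenfunctions in $L^2(\mu)$.
With the bandwidth $\eta=n^{-1/d}$ define
\[
H(x,y)=\sum_{k\ge1}\frac{e^{-\eta^2\lambda_k}}{\lambda_k}e_k(x)e_k(y),\quad
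u_n=\frac1n\sum_{i}H(\cdot,X_i),\quad
U_n=\frac1n\sum_{i<j}H(X_i,X_j).
\]
Two rates appear throughout:
\[
\eps=\begin{cases}n^{-1/2}\log n,&d=2,\\ n^{-1/d},&d\ge3,\end{cases}
\qquad\qquad
\delta=\begin{cases}n^{-1/2},&d=2,3,\\ (\log n/n)^{1/2},&d=4,\\
n^{-2/d},&d\ge5.\end{cases}
\]
Note that $\eps^2=o(\delta)$ for $d\le4$, while $\eps^2=\delta=\eta^2$ for
$d\ge5$. We write $Y_n=\OL(r_n)$ if $(\E|Y_n|^k)^{1/k}=\mathcal O(r_n)$ for every
$k\ge1$.

\subsection{Asymptotic results}

\begin{theorem}[Bahadur representation]\label{thm:baha}
Suppose that (A1) and (A2) in Appendix~\ref{sec:ass} hold. For every
$q\in[2,\infty)$ we have $\|u_n\|_q=\OL(\delta)$ and
\[
\|a_n-u_n\|_q+\|T_n-\mathrm{id}\|_{2q}^2
=\OL\big\{\delta\,(\eps^2/\delta)^{1/q}\big\}.
\]
\end{theorem}

\begin{theorem}[Limit law]\label{thm:main}
Suppose that (A1) and (A2) hold, and let $C_n=W_2^2(\mu_n,\mu)$.
\begin{enumerate}
\item[(i)] If $d\in\{2,3\}$, then $n^2\Var C_n\to2\sum_{k\ge1}\lambda_k^{-2}<\infty$
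and, with independent standard normal $\xi_k$,
\[
n(C_n-\E C_n)\ \xrightarrow{\ \mathcal L\ }\ \sum_{k\ge1}\frac{\xi_k^2-1}{\lambda_k}.
\]
\item[(ii)] If $d=4$, then $\Var C_n\sim|\Omega|\log n/(4\pi n)^2$ and
\[
\frac{4\pi n}{\sqrt{|\Omega|\log n}}\,(C_n-\E C_n)\ \xrightarrow{\ \mathcal L\ }\ N(0,1).
\]
\item[(iii)] If $d\ge5$, then $\Var C_n\asymp n^{-1-4/d}$. For every $\zeta>0$, the
Kolmogorov distance between $(C_n-\E C_n)/\sqrt{\Var C_n}$ and $N(0,1)$ is
$\mathcal O(n^{-(d-4)/(5d)+\zeta})$.
\end{enumerate}
\end{theorem}

\noindent{\bf Sketch of proof.}
Expand a test function to second order in the identity
$\int g\,d\mu_n=\int g\circ T_n\,d\mu$. This bounds $\|a_n-u_n\|_q$, up to
$\eps^2$, by the $L^q$ norm of the local cost $c(x,T_nx)$. The optimality of
$T_n$ directly controls only the $L^1$ norm of that cost. However, \eqref{dual}
survives the application of an increasing function $\Gamma$, so the optimal
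coupling also minimizes the mean of
\begin{equation}\label{trick}
\Gamma\{a_n(x)+c(x,y)\}-\Gamma\{a_n(x)\}.
\end{equation}
Taking $\Gamma(t)=t|t|^{q-1}$ bounds the $L^q$ norm of the cost by a power less
than one of $\|a_n\|_q$. The two estimates together give
Theorem~\ref{thm:baha}.

Resampling one observation changes $nC_n/2$ by approximately a difference of
two values of the potential, and changes $U_n$ by approximately the difference
of the same two values of $u_n$. Hence $nC_n/2-U_n$ has negligible variance for
$d\le4$. For $d\ge5$, the mixed derivative of the cost in the masses of two
observations is the Green function of a graph Laplacian on the cells of $T_n$.
The cells are small by Theorem~\ref{thm:baha}, and we show that this Green
function decays essentially like $|x-y|^{2-d}$. That is enough for a martingale
central limit theorem. \hfill$\Box$

\begin{corollary}[Uniform points in the square and the cube]
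If $\mu$ is uniform on $(0,1)^d$ and $d\in\{2,3\}$, then
$n(C_n-\E C_n)$ converges in law to
$\pi^{-2}\sum_{k\in\mathbb N_0^d\setminus\{0\}}(\xi_k^2-1)/|k|^2$.
\end{corollary}

\begin{remark}
Dimension four is critical because there the Green function of $\mathcal A$
just fails to be square integrable. The limit in (ii) depends on $\mu$ only
through the volume of its support.
\end{remark}

\begin{remark}
The theorem is centered at the exact mean and gives no expansion of that mean.
In (iii) we determine the order of the variance but do not show that
$n^{1+4/d}\Var C_n$ converges. The two-sample problem and non-quadratic costs are
not covered.
\end{remark}

\section{Application: a goodness-of-fit test}\label{sec:app}

Let $d\in\{2,3\}$ and $\alpha\in(0,1)$, and let $\kappa_\alpha$ be the
$(1-\alpha)$-quantile of the limit in Theorem~\ref{thm:main}(i). Reject the
hypothesis that the data have law $\mu$ if $n(C_n-\E_\mu C_n)>\kappa_\alpha$. The
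centering depends only on $\mu$ and $n$, and the test has asymptotic level
$\alpha$. Although $n\E_\mu C_n\to\infty$, it detects alternatives at the
parametric distance.

\begin{corollary}[Local power]\label{cor:power}
Assume (A1), (A2) and $d\in\{2,3\}$. Let $h$ be bounded with $\int h\,d\mu=0$, and
put $h_k=\int he_k\,d\mu$. If the sample is drawn from $(1+n^{-1/2}h)\mu$, then
\[
n(C_n-\E_\mu C_n)\ \xrightarrow{\ \mathcal L\ }\
\sum_{k\ge1}\frac{(\xi_k+h_k)^2-1}{\lambda_k}.
\]
The asymptotic power exceeds $\alpha$ unless $h=0$ almost everywhere.
\end{corollary}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Adolfsson, V. and Jerison, D. (1994). $L^p$-integrability of the second order derivatives for the Neumann problem in convex domains. \emph{Indiana Univ. Math. J.} 43.

Ajtai, M., Koml\'os, J. and Tusn\'ady, G. (1984). On optimal matchings. \emph{Combinatorica} 4.

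Ambrosio, L., Glaudo, F. and Trevisan, D. (2019). On the optimal map in the 2-dimensional random matching problem. \emph{Discrete Contin. Dyn. Syst.} 39.

Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173.

Birman, M. and Solomyak, M. (1980). \emph{Quantitative Analysis in Sobolev Imbedding Theorems and Applications to Spectral Theory}. Amer. Math. Soc.

Bojarski, B. and Haj\l asz, P. (1993). Pointwise inequalities for Sobolev functions and some applications. \emph{Studia Math.} 106.

Bouchitt\'e, G., Jimenez, C. and Rajesh, M. (2007). A new $L^\infty$ estimate in optimal mass transport. \emph{Proc. Amer. Math. Soc.} 135.

Caracciolo, S., Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90.

Chao, S.-K., Proksch, K., Dette, H. and H\"ardle, W. (2014). Confidence corridors for multivariate generalized quantile regression. arXiv:1406.4421.

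Chatterjee, S. (2008). A new method of normal approximation. \emph{Ann. Probab.} 36.

Chernozhukov, V., Galichon, A., Hallin, M. and Henry, M. (2017). Monge--Kantorovich depth, quantiles, ranks and signs. \emph{Ann. Statist.} 45.

Davies, E. B. (1989). \emph{Heat Kernels and Spectral Theory}. Cambridge Univ. Press.

del Barrio, E., Gin\'e, E. and Utzet, F. (2005). Asymptotics for $L_2$ functionals of the empirical quantile process, with applications to tests of fit based on weighted Wasserstein distances. \emph{Bernoulli} 11.

del Barrio, E., Gonz\'alez-Sanz, A., Loubes, J.-M. and Rodr\'iguez-V\'itores, D. (2025). Distributional limit theory for optimal transport. Preprint.

del Barrio, E. and Loubes, J.-M. (2019). Central limit theorems for empirical transportation cost in general dimension. \emph{Ann. Probab.} 47.

Eymard, R., Gallou\"et, T. and Herbin, R. (2000). Finite volume methods. \emph{Handbook of Numerical Analysis} VII.

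Garc\'ia Trillos, N. and Slep\v cev, D. (2015). On the rate of convergence of empirical measures in $\infty$-transportation distance. \emph{Canad. J. Math.} 67.

Goldman, M. and Huesmann, M. (2022). A fluctuation result for the displacement in the optimal matching problem. \emph{Ann. Probab.} 50.

Goldman, M., Huesmann, M. and Otto, F. (2021). Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74.

Gu, X., Luo, F., Sun, J. and Yau, S.-T. (2016). Variational principles for Minkowski type problems, discrete optimal transport, and discrete Monge--Amp\`ere equations. \emph{Asian J. Math.} 20.

Hall, P. (1984). Central limit theorem for integrated square error of multivariate nonparametric density estimators. \emph{J. Multivariate Anal.} 14.

Hallin, M., Mordant, G. and Segers, J. (2021). Multivariate goodness-of-fit tests based on Wasserstein distance. \emph{Electron. J. Stat.} 15.

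Heyde, C. C. and Brown, B. M. (1970). On the departure from normality of a certain class of martingales. \emph{Ann. Math. Statist.} 41.

Kitagawa, J., M\'erigot, Q. and Thibert, B. (2019). Convergence of a Newton algorithm for semi-discrete optimal transport. \emph{J. Eur. Math. Soc.} 21.

Ledoux, M. (2019). A fluctuation result in dual Sobolev norm for the optimal matching problem. Unpublished note.

Manole, T., Balakrishnan, S., Niles-Weed, J. and Wasserman, L. (2023). Central limit theorems for smooth optimal transport maps. Preprint.

Sommerfeld, M. and Munk, A. (2018). Inference for empirical Wasserstein distances on finite spaces. \emph{J. R. Stat. Soc. B} 80.

Stein, E. M. (1970). \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton Univ. Press.
\par}

\appendix
\section{Assumptions and quoted results}\label{sec:ass}

\begin{enumerate}
\item[(A1)] $\Omega\subset\R^d$, $d\ge2$, is open, bounded and convex.
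\item[(A2)] $\mu$ is a probability measure on $\Omega$ whose density $\rho$ is
Lipschitz and satisfies $\inf_\Omega\rho>0$.
\end{enumerate}
The boundary need not be smooth. The assumptions imply
$\mu\{B(x,r)\}\asymp r^d$ for $x\in\bar\Omega$ and bounded $r$. Constants in
$\lesssim$ depend only on $\Omega$, $\rho$ and the exponents in use, and $n$ is
taken large. We use the following results.

\begin{enumerate}
\item[(F1)] (Davies, 1989; Birman and Solomyak, 1980.) The semigroup
$e^{-s\mathcal A}$ has a symmetric Markov kernel $p_s$ with respect to $\mu$. It
satisfies $p_s\lesssim s^{-d/2}$ for $s\le1$ and
$|p_s-1|\lesssim e^{-\lambda_1s}$ for $s\ge1$. Moreover
$\#\{k:\lambda_k\le\lambda\}\sim(2\pi)^{-d}|B(0,1)|\,|\Omega|\lambda^{d/2}$.
Thus $G(x,y)=\int_0^\infty\{p_s(x,y)-1\}ds$ defines an operator $G$ which is
bounded on every $L^p(\mu)$ and inverts $\mathcal A$ on functions of mean zero.

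\item[(F2)] For $1<p\le2$ and $h\in L^2(\mu)$ of mean zero,
$\|Gh\|_{W^{2,p}(\Omega)}\lesssim\|h\|_p$. For the Neumann Laplacian on a convex
domain this is the theorem of Adolfsson and Jerison (1994); the case $d=2$
follows from $d=3$ by considering $\Omega\times(0,1)$. In general, $g=Gh$ solves
the Neumann problem $-\Delta g=h+\nabla\log\rho\cdot\nabla g$. The last term is
absorbed by interpolating $\|\nabla g\|_p$ between $\|\nabla^2g\|_p$ and
$\|g\|_p\lesssim\|h\|_p$.

\item[(F3)] (Stein, 1970.) There is one linear extension operator
$g\mapsto\bar g$ which is bounded from $W^{k,p}(\Omega)$ to $W^{k,p}(\R^d)$ for
all $k\ge0$ and $1\le p\le\infty$.

\item[(F4)] (Bojarski and Haj\l asz, 1993.) Let $g\in W^{2,p}(\R^d)$,
$P_x(y)=g(x)+\nabla g(x)\cdot(y-x)$ and $M=\mathcal M|\nabla^2g|$, where
$\mathcal M$ is the Hardy--Littlewood maximal operator. For $x,y$ outside a null
set,
\[
|g(y)-P_x(y)|+|x-y|\,|\nabla g(x)-\nabla g(y)|\lesssim|x-y|^2\{M(x)+M(y)\}.
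\]

\item[(F5)] (Garc\'ia Trillos and Slep\v cev, 2015, Theorem 1.2.) Probability
densities $\rho_1,\rho_2$ on the unit cube with values in $[1/K,K]$ satisfy
$W_\infty(\rho_1,\rho_2)\le C_K\|\rho_1-\rho_2\|_\infty$.

\item[(F6)] (Gu et al., 2016; Kitagawa et al., 2019.) Fix distinct points $y_i$
and let $\nu=\sum_i\nu_i\delta_{y_i}$ with all $\nu_i>0$. The closures $L_i$ of
the cells $\{T=y_i\}$ are convex, and $L_i\cap L_j$ is orthogonal to $y_j-y_i$.
The function $S$ is $C^2$ on the open simplex. Its gradient is $(b(y_i))_i$
modulo constants, and its Hessian is $\sL^{-1}$ on vectors with sum zero, where
\[
(\sL\varphi)_i=\sum_{j\ne i}\gamma_{ij}(\varphi_i-\varphi_j),\qquad
\gamma_{ij}=\frac1{|y_i-y_j|}\int_{L_i\cap L_j}\rho\,d\mathcal H^{d-1}.
\]

\item[(F7)] (Hall, 1984.) Let $H$ be a symmetric degenerate kernel depending on
$n$, and $H_2(x,y)=\int H(x,z)H(y,z)\mu(dz)$. If
$\E H_2^2+n^{-1}\E H^4=o\{(\E H^2)^2\}$, then $\sum_{i<j}H(X_i,X_j)$ divided by
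its standard deviation tends in law to $N(0,1)$.

\item[(F8)] (Heyde and Brown, 1970.) Let $D_i$ be martingale differences,
$V=\sum_i\E(D_i^2\mid\mathcal F_{i-1})$ and $\sigma^2=\E V$. The Kolmogorov
distance from $\sum_iD_i/\sigma$ to $N(0,1)$ is at most
$C\{\sigma^{-4}(\sum_i\E D_i^4+\Var V)\}^{1/5}$.
\end{enumerate}

\section{Proofs}\label{sec:proofs}

\subsection{Preliminary bounds}

Let $k_\eta=\eta^{-d}k(\cdot/\eta)$, where $k$ is the uniform density on the unit
ball, and put $Jg=\bar g*k_\eta$. By (F3), the symmetry of $k$ and $\eta^{-d}=n$,
\begin{equation}\label{J}
\begin{gathered}
\|Jg-g\|_p\lesssim\eta^2\|g\|_{W^{2,p}},\qquad\|Jg\|_2\lesssim\sqrt n\,\|g\|_1,\\
\|Jg\|_\infty\lesssim\min(n\|g\|_1,\|g\|_\infty).
\end{gathered}
\end{equation}
For a probability measure $\nu$ on $\Omega$ define
\[
u_\nu=\int H(\cdot,y)\,\nu(dy),\qquad
\tilde u_\nu(x)=\int J[G(x,\cdot)]\,d(\nu-\mu),\qquad w_\nu=\nu*k_\eta .
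\]
Both $u_\nu$ and $\tilde u_\nu$ have $\mu$-mean zero.

\begin{lemma}\label{lem:prelim}
We have $\|H\|_\infty\lesssim n\eps^2$ and
$\sup_x\|H(x,\cdot)\|_2^2\lesssim n\delta^2$. If $\nu$ is the empirical measure of
$n-2$, $n-1$ or $n$ observations from $\mu$, then for every $q\in[1,\infty)$
\[
\|u_\nu\|_q=\OL(\delta),\quad\|\tilde u_\nu-u_\nu\|_q=\OL(\eps^2),\quad
\int w_\nu^q\,dx=\OL(1),\quad W_q(\nu,\mu)=\OL(\eps).
\]
\end{lemma}

\begin{proof}
Since $H=\int_{\eta^2}^\infty(p_s-1)ds$, we have
$\|H(x,\cdot)\|_2^2\le\int_{\eta^2}^\infty s\,|p_s(x,x)-1|\,ds$. The two bounds on
$H$ follow from (F1).

Write $G=H+H'$, where $\|H'(x,\cdot)\|_1\le2\eta^2$. As
$H(x,\cdot)=G\{p_{\eta^2}(x,\cdot)-1\}$, (F1) and (F2) give
$\|H(x,\cdot)\|_{W^{2,2}}\lesssim\sqrt n$. By \eqref{J}, the function
$J[G(x,\cdot)]-H(x,\cdot)$ has $L^2$ norm $\lesssim\sqrt n\,\eta^2$ and supremum
norm $\lesssim n\eps^2$. By Bernstein's inequality, the centered sample mean of a
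function $g$ is $\OL(n^{-1/2}\|g\|_2+n^{-1}\|g\|_\infty)$. Applying this at each
$x$ and integrating proves the first two random bounds. The third holds because
$w_\nu$ has bounded support and $w_\nu(x)$ is at most a constant times a binomial
variable with bounded mean.

For $W_q$ we use the dyadic scheme of Ajtai et al.\ (1984). By monotonicity in
$q$ it suffices to show $\E W_q^q\lesssim\eps^q$ for $q\ge2$. A bi-Lipschitz map
reduces the problem to the unit cube, with a density bounded above and below.
Let $\nu^{(j)}=\sum_Q\nu(Q)\mu(\cdot\mid Q)$, summed over dyadic cubes of side
$2^{-j}$, so that $\nu^{(0)}=\mu$. Let $\Delta_Q$ be the maximum of
$|\nu(Q'\mid Q)-\mu(Q'\mid Q)|$ over the children $Q'$ of $Q$. Apply (F5) within
$Q$ if $\Delta_Q$ is small, and the diameter bound otherwise. This gives
\[
W_q^q(\nu^{(j)},\nu^{(j+1)})\lesssim2^{-jq}\sum_Q\nu(Q)\Delta_Q^q .
\]
Given that $Q$ contains $N\ge1$ observations, $\E\Delta_Q^q\lesssim N^{-q/2}$. For
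$2^{-j}\ge\eta$ the expectation of the display is therefore
$\lesssim\{2^{-j}(n2^{-jd})^{-1/2}\}^q$. The terms in braces sum to
$\mathcal O(\eps)$. At the first level with $2^{-j}<\eta$ we have
$W_q(\nu^{(j)},\nu)\lesssim\eta$. The triangle inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:baha}}

The next lemma is deterministic. Theorem~\ref{thm:baha} follows from it,
Lemma~\ref{lem:prelim} and H\"older's inequality, since $D=\OL(\eps^2)$ and
$\|\tilde u_\nu\|_q=\OL(\delta)$ for $\nu=\mu_n$.

\begin{lemma}\label{lem:det}
Let $q\ge2$ and let $\nu$ be finitely supported in $\Omega$. Put
$\chi=|\nabla a|^2/2$ and
\[
D=\{W_{4q}^2(\nu,\mu)+\eta^2\}\Big\{1+\Big(\int w_\nu^{2q-1}dx\Big)^{1/(2q)}\Big\}.
\]
Then $\|a\|_q\lesssim\|\tilde u_\nu\|_q+D$ and
$\|a-\tilde u_\nu\|_q+\|\chi\|_q\lesssim D^{1/q}(\|\tilde u_\nu\|_q+D)^{1-1/q}$.
\end{lemma}

\begin{proof}
On an auxiliary space with expectation $\mathbf E$, take $x\sim\mu$ and $y=T(x)$.
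Take $x'\sim\mu$ such that $(x',y)$ is optimal for $W_{4q}$. Let $z=y+\eta Z$,
where $Z$ is independent of everything else with density $k$. Then $z$ has
density $w_\nu$.

\emph{Step 1: linearization.} Let $p=q/(q-1)$, and let $h$ be bounded with mean
zero and $\|h\|_p\le1$. Let $g$ be the extension of $Gh$, and use the notation of
(F4). By (F2), (F3) and the maximal theorem, $\|M\|_{L^p(\R^d)}\lesssim1$. We have
\[
\int ha\,d\mu=\int\nabla g\cdot\nabla a\,d\mu=\mathbf EP_x(y)-\int g\,d\mu,\qquad
\int h\tilde u_\nu\,d\mu=\mathbf Eg(z)-\int Jg\,d\mu .
\]
Since $\mathbf EP_{x'}(z)=\mathbf EP_{x'}(y)$, it follows that
\[
\int h(a-\tilde u_\nu)\,d\mu=\mathbf E\{P_x(y)-P_{x'}(y)\}
+\mathbf E\{P_{x'}(z)-g(z)\}+\int(Jg-g)\,d\mu .
\]
The last term is $\mathcal O(\eta^2)$ by \eqref{J}. In the first term,
\[
P_x(y)-P_{x'}(y)=P_x(x')-g(x')+\{\nabla g(x)-\nabla g(x')\}\cdot(y-x').
\]
By (F4) this is $\lesssim(|x-y|^2+|x'-y|^2)\{M(x)+M(x')\}$ in absolute value. Both
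$x$ and $x'$ have law $\mu$, so the expectation is $\lesssim\|\chi\|_q+D$. The
second term is $\lesssim\mathbf E|z-x'|^2\{M(x')+M(z)\}$. The part with $M(x')$ is
$\lesssim D$, and
\[
\mathbf E|z-x'|^2M(z)\le\Big\{\mathbf E\frac{M(z)^p}{w_\nu(z)}\Big\}^{1/p}
\big\{\mathbf E|z-x'|^{2q}w_\nu(z)^{q-1}\big\}^{1/q}\lesssim D
\]
by the Cauchy--Schwarz inequality in the last factor. As $a-\tilde u_\nu$ has mean
zero, duality gives
\begin{equation}\label{step1}
\|a-\tilde u_\nu\|_q\lesssim\|\chi\|_q+D .
\end{equation}

\emph{Step 2: the remainder.} Let $\Gamma(t)=t|t|^{q-1}$. For $t\in\R$ and $s\ge0$,
\[
\Gamma(t+s)-\Gamma(t)=q\int_t^{t+s}|r|^{q-1}dr\asymp s(|t|+s)^{q-1}.
\]
Put $\chi'=c(x',y)$. By \eqref{dual}, $a(x)+\chi(x)=b(y)\le a(x')+\chi'$. Since
$\Gamma$ is increasing and $\mathbf E\Gamma\{a(x)\}=\mathbf E\Gamma\{a(x')\}$,
\[
\mathbf E\big[\Gamma\{a(x)+\chi(x)\}-\Gamma\{a(x)\}\big]
\le\mathbf E\big[\Gamma\{a(x')+\chi'\}-\Gamma\{a(x')\}\big].
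\]
This is the minimality of \eqref{trick}. H\"older's inequality now gives
\begin{equation}\label{step2}
\|\chi\|_q^q\lesssim\mathbf E\chi'\{|a(x')|+\chi'\}^{q-1}\lesssim D(\|a\|_q+D)^{q-1}.
\end{equation}

By \eqref{step1} and \eqref{step2},
$\|a\|_q\le\|\tilde u_\nu\|_q+CD^{1/q}(\|a\|_q+D)^{1-1/q}$. Young's inequality
yields the first assertion. Substituting it into \eqref{step2} and \eqref{step1}
yields the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for $d\le4$ and of Corollary \ref{cor:power}}

From now on $f=nS(\mu_n)=nC_n/2$.

\begin{lemma}\label{lem:ES}
For every $d\ge2$, $\Var(f-U_n)\lesssim n\delta^2(\eps^2/\delta)^{1/d}$.
\end{lemma}

\begin{proof}
Let $r=\delta(\eps^2/\delta)^{1/(2d)}$, which is the rate in
Theorem~\ref{thm:baha} for $q=2d\ge4$. Then $\eps^2\lesssim r$. Put $Y=f-U_n$, and
let primes denote the result of replacing $X_1$ by an independent copy $X_1'$. By
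the Efron--Stein inequality and symmetry, $\Var Y\le n\E(Y-Y')_+^2$.

Duality gives $f-f'\le b_n(X_1)-b_n(X_1')$. Also $U_n-U_n'=v(X_1)-v(X_1')$, where
$v=n^{-1}\sum_{j\ge2}H(\cdot,X_j)$ satisfies $\|v-u_n\|_\infty\lesssim\eps^2$.
Hence
\[
(Y-Y')_+\le\{b_n(X_1)-v(X_1)\}_++|b_n(X_1')-v(X_1')| .
\]
We show that each term has second moment $\mathcal O(r^2)$.

For the second term, put
$N=(\mathcal M|\nabla\bar a_n|^{d+1})^{1/(d+1)}$. Morrey's inequality gives
$|a_n(y)-a_n(x)|\lesssim|x-y|N(y)$, so
\[
0\le a_n(y)-b_n(y)=\sup_x\{a_n(y)-a_n(x)-c(x,y)\}\lesssim N(y)^2 .
\]
By the maximal theorem, (F3) and Poincar\'e's inequality,
$\|a_n-b_n\|_{2d}\lesssim\|\nabla a_n\|_{4d}^2=\OL(r)$. With
Theorem~\ref{thm:baha} this gives $\|b_n-v\|_2=\OL(r)$. Since $X_1'$ is independent
of the sample, the second term is as required.

For the first term, given the sample, draw $x$ from
$\mu(\cdot\mid B(X_1,\eta))$. By \eqref{dual},
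\[
b_n(X_1)-v(X_1)\le C\eps^2+(a_n-u_n)(x)+\{v(x)-v(X_1)\}.
\]
By exchangeability,
$\E(a_n-u_n)(x)^2\lesssim\E\int(a_n-u_n)^2w_{\mu_n}\,d\mu$. This is
$\mathcal O(r^2)$ by the Cauchy--Schwarz inequality, Theorem~\ref{thm:baha} and
Lemma~\ref{lem:prelim}. The pair $(x,X_1)$ is independent of $v$ and has density
$\lesssim\eta^{-d}$ on pairs at distance below $\eta$. Integrating along segments
in the convex set $\Omega$ gives
\[
\E\{v(x)-v(X_1)\}^2\lesssim\eta^2\E\|\nabla v\|_2^2
\le\frac{\eta^2}n\sum_{k\ge1}\frac{e^{-2\eta^2\lambda_k}}{\lambda_k}
\le\frac{\eta^2}n\|H\|_\infty\lesssim\eps^4.\qedhere
\]
\end{proof}

We have $\E U_n=0$ and
\begin{equation}\label{varU}
\Var(2U_n)=2(1-n^{-1})\,\E H^2,\qquad
\E H^2=\sum_{k\ge1}\lambda_k^{-2}e^{-2\eta^2\lambda_k}\lesssim n\delta^2 .
\end{equation}

\emph{Part (i).} Lemma~\ref{lem:ES} shows that $n(C_n-\E C_n)-2U_n\to0$ in $L^2$,
and $\sum_k\lambda_k^{-2}<\infty$ by (F1). Let $\xi_{nk}=n^{-1/2}\sum_ie_k(X_i)$.
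For fixed $K$, the first $K$ eigenfunctions contribute
$\sum_{k\le K}\lambda_k^{-1}(\xi_{nk}^2-1)+o_P(1)$ to $2U_n$. The others contribute
a centered variable with variance at most $2\sum_{k>K}\lambda_k^{-2}$. The central
limit theorem, followed by $K\to\infty$, proves the convergence in law. The limit
of the variance follows from \eqref{varU}.

\emph{Part (ii).} By (F1), $\#\{k:\lambda_k\le\lambda\}\sim|\Omega|\lambda^2/(32\pi^2)$.
Therefore
\[
\E H^2\sim\frac{|\Omega|}{16\pi^2}\log\eta^{-2}=\frac{|\Omega|\log n}{32\pi^2}.
\]
Furthermore $\E H_2^2\le\sum_k\lambda_k^{-4}<\infty$ and
$n^{-1}\E H^4\le n^{-1}\|H\|_\infty^2\E H^2\lesssim\log n$, so (F7) applies.
Lemma~\ref{lem:ES} gives $\Var(f-U_n)=o(\log n)$, and (ii) follows from
\eqref{varU}. \hfill$\Box$

\medskip\emph{Proof of Corollary \ref{cor:power}.} The likelihood ratios have
second moment $(1+\|h\|_2^2/n)^n$, which is bounded. Hence the remainders in the
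proof of (i) stay negligible in probability under the alternatives. Under these
alternatives $(\xi_{nk})_{k\le K}$ tends in law to $(\xi_k+h_k)_{k\le K}$, which
gives the stated limit. Finally, for every $t>0$ the probability
$\P\{(\xi_k+h_k)^2>t\}$ is strictly increasing in $|h_k|$. Conditioning on all
other terms gives the assertion on the power. \hfill$\Box$

\subsection{The variance for $d\ge5$}

Here $\delta=\eps^2=\eta^2$. Lemma~\ref{lem:ES} and \eqref{varU} give
$\Var f\lesssim n\eta^4$. For the converse we show that a cluster of boundedly
many observations raises the mean of $f$.

By exchangeability, $\E b_n(X_i)=\E S(\mu_n)\le C_0\eta^2$. Put
$\beta=(C_0+1)\eta^2$. Independently of the sample take $z\sim\mu$ and, given $z$,
independent $Z_1,\dots,Z_K$ from $\mu(\cdot\mid B(z,\eta))$. Let $f^*$ be the value
of $f$ after $X_1,\dots,X_K$ are replaced by $Z_1,\dots,Z_K$. An admissible dual
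pair for the new sample is
\[
a^*(x)=\max\{a_n(x),\ \beta-\tfrac12(|x-z|-\eta)_+^2\},\qquad
b^*(Z_i)=\beta,\qquad b^*(X_j)=b_n(X_j).
\]
Thus $f^*-f\ge K\beta-\sum_{i\le K}b_n(X_i)-n\int(a^*-a_n)\,d\mu$. Averaging first
over $z$,
\[
n\,\E\int(a^*-a_n)\,d\mu\lesssim
n\,\E\int(\beta+|a_n|)\big\{\eta+(\beta+|a_n|)^{1/2}\big\}^d\,d\mu\lesssim\eta^2
\]
by Theorem~\ref{thm:baha}, with constants not depending on $K$. We can therefore
fix $K$ such that $\E f^*-\E f\ge\eta^2$.

Let $f_j$ be the Hoeffding kernel of $f$ of order $j$. Then
\[
\Var f=\sum_{j\ge1}\binom nj\|f_j\|_{L^2(\mu^{\otimes j})}^2,\qquad
\E f^*-\E f=\sum_{j=1}^K\binom Kj\E f_j(Z_1,\dots,Z_j).
\]
The law of $(Z_1,\dots,Z_j)$ has density $\lesssim\eta^{d-dj}=n^{j-1}$ with respect
to $\mu^{\otimes j}$. Hence
$|\E f_j(Z_1,\dots,Z_j)|^2\lesssim n^{j-1}\|f_j\|^2\lesssim n^{-1}\Var f$. We conclude
that
\begin{equation}\label{var5}
\Var f\asymp n\eta^4,
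\end{equation}
which is the first assertion of (iii).

\subsection{First and second differences for $d\ge5$}

Fix a large $q$ and put $\Lambda=n^{3/q}$ and $\ell=\Lambda\eta$. In powers
$\Lambda^C$ the exponent depends only on $d$. Call a finitely supported $\nu$
\emph{regular} if
\[
W_{4q}(\nu,\mu)\le n^{1/q}\eta,\qquad\int w_\nu^{2q-1}dx\le n,\qquad
\|\tilde u_\nu\|_q\le n^{1/q}\eta^2 .
\]
The regular measures form a convex set. By Lemma~\ref{lem:prelim}, an empirical
measure of $n-2$, $n-1$ or $n$ observations is regular outside an event of
probability $\mathcal O(n^{-A})$, for every $A$.

\begin{lemma}\label{lem:sup}
If $\nu$ is regular, then $L_i\subset\bar B(y_i,\ell)$ and
$|b(y_i)|\le\Lambda^2\eta^2$ for every atom $y_i$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:det} gives $\|a\|_q+\|\chi\|_q\lesssim n^{3/q}\eta^2$. We pass to the
supremum as in Bouchitt\'e et al.\ (2007). Let $R=|x_0-y_i|$ be the largest
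displacement, with $x_0\in L_i$, and let $z=(x_0+y_i)/2$. For
$x\in\Omega\cap B(z,R/8)$, the monotonicity of $T$ gives
\[
(Tx-x)\cdot(x-x_0)\ge(y_i-x)\cdot(x-x_0)=R^2/4-|x-z|^2\ge R^2/5 .
\]
So $|Tx-x|\ge R/5$ on this set, and $R^{2q+d}\lesssim\|\chi\|_q^q$. Thus
$R\lesssim n^{2/q}\eta$. The function $a$ is $R$-Lipschitz, and averaging over a
ball of radius $\eta$ gives
$\|a\|_\infty\lesssim n^{1/q}\|a\|_q+R\eta\lesssim n^{4/q}\eta^2$. Finally
$b(y_i)=a+\chi$ on the interior of $L_i$.
\end{proof}

Fix $n-2$ points $z_j$ and two further points $x,y$, all distinct. For
$s,t\in[0,1]$ put $N=n-2+s+t$ and
\[
\nu_{s,t}=\frac1N\Big(\sum_j\delta_{z_j}+s\delta_x+t\delta_y\Big),\qquad
\Phi(s,t)=NS(\nu_{s,t}).
\]
By (F6) and \eqref{dual}, with $\nu=\nu_{s,t}$,
\begin{equation}\label{deriv}
\partial_s\Phi=b(x),\qquad\partial_t\Phi=b(y),\qquad
\partial_s\partial_t\Phi=\frac1N\big\langle\delta_x-\nu,\sL^{-1}(\delta_y-\nu)\big\rangle .
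\end{equation}
The first identity holds for $s>0$, the second for $t>0$ and the third for
$s,t>0$.

\begin{lemma}\label{lem:diff}
Suppose that the four measures $\nu_{s,t}$ with $s,t\in\{0,1\}$ are regular. Then
$|\Phi(1,t)-\Phi(0,t)|\le\Lambda^2\eta^2$ for $t\in\{0,1\}$, and
\[
|\Phi(1,1)-\Phi(1,0)-\Phi(0,1)+\Phi(0,0)|\lesssim\Lambda^Cn^{-1}(|x-y|+\eta)^{2-d}.
\]
\end{lemma}

\begin{proof}
Each $\nu_{s,t}$ is a convex combination of the four measures and is therefore
regular. The first bound follows from \eqref{deriv} and Lemma~\ref{lem:sup}. It
implies the second when $R:=|x-y|\le\Lambda^d\ell$, because
$\eta^2=n^{-1}\eta^{2-d}$.

Let $R>\Lambda^d\ell$. As $\Phi$ is Lipschitz with a bounded constant, restricting
$(s,t)$ to $[n^{-2},1]^2$ changes the mixed difference by $\mathcal O(n^{-2})$. It
thus suffices to prove, for $s,t\ge n^{-2}$,
\begin{equation}\label{green}
\big|\big\langle\delta_x-\nu,\sL^{-1}(\delta_y-\nu)\big\rangle\big|\lesssim\Lambda^CR^{2-d}.
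\end{equation}
Enumerate the atoms as $y_i$, and put $l_{ij}=|y_i-y_j|$,
\[
\cE(\varphi)=\sum_{i<j}\gamma_{ij}(\varphi_i-\varphi_j)^2,\qquad
m_i=\nu_i+\sum_j\gamma_{ij}l_{ij}^2\ \ge\ n^{-3}.
\]
Neighboring atoms, that is, those with $\gamma_{ij}>0$, satisfy $l_{ij}\le2\ell$.

\emph{Step 1: Poincar\'e and Nash inequalities.} We use the translation estimate
of finite volume theory (Eymard et al., 2000). Let $\tilde\varphi=\varphi_i$ on
$L_i$. Consider a generic segment from $z$ to $z+h$ in $\Omega$, with direction
$e=h/|h|$. Whenever it passes from $L_i$ to $L_j$, the number
$\theta_{ij}=e\cdot(y_j-y_i)$ is positive. These numbers sum to
$e\cdot\{T(z+h)-T(z)\}\le|h|+2\ell$. Hence
\[
|\tilde\varphi(z+h)-\tilde\varphi(z)|^2\le(|h|+2\ell)
\sum_{\text{faces crossed}}\frac{(\varphi_i-\varphi_j)^2}{\theta_{ij}} .
\]
The set of $z$ for which a given face is crossed has volume at most
$\mathcal H^{d-1}(L_i\cap L_j)|h|\theta_{ij}/l_{ij}$. Therefore
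\[
\int_{z,z+h\in\Omega}|\tilde\varphi(z+h)-\tilde\varphi(z)|^2dz
\lesssim|h|(|h|+\ell)\,\cE(\varphi).
\]
Comparing $\tilde\varphi$ with its global average, and with its averages over
balls of radius $r\in[\ell,1]$, we obtain
\[
\Var_\nu\varphi\lesssim\cE(\varphi),\qquad
\sum_i\nu_i\varphi_i^2\lesssim r^2\cE(\varphi)+r^{-d}\Big(\sum_i\nu_i|\varphi_i|\Big)^2 .
\]

Next we replace $\nu$ by $m$. The convex set $L_i$ has perimeter
$\lesssim\ell^{d-1}$, so $\sum_j\gamma_{ij}l_{ij}^2\lesssim\ell^d=\Lambda^d/n$.
Every atom other than $x,y$ has $\nu_i\ge1/n$, and thus $m_i\lesssim\Lambda^d\nu_i$.
If $y_i\in\{x,y\}$, all its neighbors are atoms of this kind, and
\[
\sum_j\gamma_{ij}l_{ij}^2\varphi_i^2\le8\ell^2\cE(\varphi)
+2\sum_{j:\gamma_{ij}>0}m_j\varphi_j^2 .
\]
Consequently
$\|\varphi\|_{L^2(m)}^2\lesssim\Lambda^d\sum_i\nu_i\varphi_i^2+\ell^2\cE(\varphi)$.
With $B$ a constant multiple of $\Lambda^d$ and $r\in[\ell,1]$,
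\begin{equation}\label{nash}
\inf_{\kappa\in\R}\|\varphi-\kappa\|_{L^2(m)}^2\le B\cE(\varphi),\qquad
\|\varphi\|_{L^2(m)}^2\le B\big\{r^2\cE(\varphi)+r^{-d}\|\varphi\|_{L^1(m)}^2\big\}.
\end{equation}

\emph{Step 2: heat kernel bounds.} Let $Q_\tau(i,j)$ be the kernel of
$\exp(-\tau m^{-1}\sL)$ with respect to $m$. We apply the methods of Nash and
Davies (see Davies, 1989). The function
$I(\tau)=Q_{2\tau}(i,i)=\|Q_\tau(i,\cdot)\|_{L^2(m)}^2$ satisfies $I(0)\le n^3$
and, by \eqref{nash},
\[
I'=-2\cE\{Q_\tau(i,\cdot)\}\le-\frac{2(I-Br^{-d})}{Br^2}.
\]
So $I(\tau)\le Br^{-d}+n^3e^{-2\tau/(Br^2)}$. Choose $r^2=\tau/(2B\log n)$ and use
the Cauchy--Schwarz inequality to obtain
\begin{equation}\label{ondiag}
\max_{i,j}Q_\tau(i,j)\lesssim\Lambda^C\tau^{-d/2},\qquad4B\ell^2\log n\le\tau\le1 .
\end{equation}

For small times let $\theta=4\log n/R$, so that $2\theta\ell\le1$. Put
$\phi_i=\theta|y_i-x|$, $\psi_i=e^{\phi_i}Q_\tau(x,i)$ and
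$F(\tau)=\sum_im_i\psi_i^2$. Then
\[
F'=-2\sum_{i<j}\gamma_{ij}\{\psi_i^2+\psi_j^2-2\psi_i\psi_j\cosh(\phi_i-\phi_j)\}
\le C\theta^2\sum_{i<j}\gamma_{ij}l_{ij}^2(\psi_i^2+\psi_j^2)\le C\theta^2F .
\]
Hence $Q_\tau(x,y)\le n^3e^{C\theta^2\tau-\theta R}\lesssim1$ for
$\tau\le\tau_0:=\theta^{-2}$. Since $R>\Lambda^d\ell$, the time $\tau_0$ lies in
the range of \eqref{ondiag}.

\emph{Step 3: integration in time.} The bilinear form in \eqref{green} equals
\[
\int_0^\infty\sum_{i,j}(\delta_x-\nu)_i(\delta_y-\nu)_j\,Q_\tau(i,j)\,d\tau .
\]
Because $\nu\le m$, we have $0\le\sum_jQ_\tau(i,j)\nu_j\le1$. So the integrand is
at most $Q_\tau(x,y)+2$ in absolute value. By Step 2, the integral over $[0,1]$ is
$\lesssim1+\Lambda^C\tau_0^{1-d/2}$. For $\tau\ge1$, the spectral gap in
\eqref{nash} and the bound \eqref{ondiag} at time one show that the integrand is
$\lesssim\Lambda^Ce^{-(\tau-1)/B}$ in absolute value. As $\log n\lesssim\Lambda$,
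this proves \eqref{green}.
\end{proof}

\subsection{Proof of the normal approximation for $d\ge5$}

Let $X_1',\dots,X_n'$ be an independent sample, and let $\Delta_i$ subtract from a
statistic its value with $X_i$ replaced by $X_i'$. Then $f-\E f=\sum_iD_i$, with
martingale differences $D_i=\E(\Delta_if\mid X_1,\dots,X_i)$.

Fix $k\ne i$. Apply Lemma~\ref{lem:diff} with the points $X_j$, $j\ne i,k$, to
each of the four pairs $x\in\{X_i,X_i'\}$, $y\in\{X_k,X_k'\}$. Then
$\Delta_k\Delta_if$ is a signed sum of the four mixed differences. Likewise
$\Delta_if$, before or after resampling $X_k$, is a difference of two first
differences. Let $\mathcal B$ be the event that one of the nine empirical measures
involved is not regular. Since $0\le f\lesssim n$,
\begin{align*}
|\Delta_if|&\lesssim\Lambda^2\eta^2+n\mathbf 1_{\mathcal B},\\
|\Delta_k\Delta_if|&\lesssim\Lambda^Cn^{-1}\sum_{x,y}|x-y|^{2-d}+n\mathbf 1_{\mathcal B},
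\end{align*}
and $\P(\mathcal B)=\mathcal O(n^{-A})$ for every $A$. In particular
$\sum_i\E D_i^4\lesssim n\Lambda^8\eta^8$.

Let $V_i=\E(D_i^2\mid X_1,\dots,X_{i-1})$. For $k<i$, let $D_i^{(k)}$ be $D_i$ with
$X_k$ replaced by $X_k'$. Then
\[
|\Delta_kV_i|\le\E\big\{|D_i+D_i^{(k)}|\,|D_i-D_i^{(k)}|\ \big|\ X_1,\dots,X_{i-1},X_k'\big\}.
\]
Apart from terms that are $\OL(n^{-A})$ for every $A$, the first factor is
$\lesssim\Lambda^2\eta^2$. The second is at most the conditional expectation of
$|\Delta_k\Delta_if|$. Both $X_i$ and $X_i'$ are integrated out, and
$\sup_y\int|x-y|^{2-d}\mu(dx)<\infty$. It follows that
$\E(\Delta_kV_i)^2\lesssim\Lambda^C\eta^4n^{-2}$. By the Efron--Stein inequality,
$\Var V_i\lesssim\Lambda^C\eta^4/n$, and so $V=\sum_iV_i$ satisfies
$\Var V\lesssim\Lambda^Cn\eta^4$.

By \eqref{var5}, $\sigma^2=\Var f\asymp n\eta^4$. Therefore
\[
\sigma^{-4}\Big(\sum_i\E D_i^4+\Var V\Big)
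\lesssim\Lambda^C\Big(\frac1n+\frac1{n\eta^4}\Big)\lesssim n^{3C/q}\,n^{-(d-4)/d}.
\]
Since $q$ may be taken arbitrarily large, (F8) completes the proof of
Theorem~\ref{thm:main}(iii). \hfill$\Box$

\end{document}
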